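\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand\CC{{\mathbb C}}
\newcommand\FF{{\mathbb F}}
\newcommand\PP{{\mathbb P}}
\newcommand\defn[1]{{\bf #1}}
\newcommand\wt[1]{{\widetilde{#1}}}
\newcommand\dlog{\operatorname{dlog}}

\begin{document}

\title[Segre-MacPherson structure constants]{The signs of
  Segre-MacPherson structure constants on Kac-Moody flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that the structure constants for the Segre-MacPherson classes of
  Schubert cells alternate in sign on Kac-Moody flag varieties $G/P$, and
  that they do so torus-equivariantly. The nonequivariant statement for
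  finite-dimensional $G$, conjectured by Mihalcea and by Knutson and
  Zinn-Justin, is a theorem of Sch\"urmann, Simpson and Wang. We also show
  that the nonequivariant constants count the critical points of an explicit
  ratio of Pl\"ucker coordinates, which answers for Schubert cells their
  question of what these numbers count. The proofs take place on a normal
  crossings compactification built over a Bott-Samelson manifold.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction and the main theorems}

Let $G$ be the complex Kac-Moody group of an arbitrary generalized Cartan
matrix, symmetrizable or not, as constructed in \cite{KumarBook}. Let $T$ be
its maximal torus, $B=TU$ and $B^-=TU^-$ its opposite Borel subgroups, and $W$
its Weyl group, with simple roots $\alpha_i$ and simple reflections $r_i$.
Choose a parabolic subgroup $P\supseteq B$ of finite type, and identify $W/W_P$
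with the set $W^P$ of minimal coset representatives. For $w,u\in W^P$ the
\defn{flag variety} $X=G/P$ contains the cells
$$ X_w^\circ := BwP/P, \qquad\qquad X^u_\circ := B^-uP/P, $$
of dimension $\ell(w)$ and codimension $\ell(u)$ respectively. Besides the
finite-dimensional flag manifolds, the examples include affine flag varieties
and affine Grassmannians.

We write $H_T^*$ for the equivariant cohomology of a point, identifying a
weight with the first Chern class of the corresponding $T$-representation,
and $\FF$ for the fraction field of $H_T^*$.

\subsection{The Demazure-Lusztig operators}

In the twisted group algebra $\FF[W]$, put
$$ \partial_i := \frac{1}{\alpha_i}(1-r_i), \qquad\qquad
   \tau_i := r_i-\partial_i
   = -\frac1{\alpha_i}+\frac{1+\alpha_i}{\alpha_i}\,r_i . $$
The \defn{Demazure-Lusztig operators} $\tau_i$ square to $1$ and satisfy the
braid relations \cite{Lusztig,AM}. (Each of these relations involves only a
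finite root system of rank at most $2$.) So they define elements $\tau_w$ with
$\tau_v\tau_w=\tau_{vw}$. Each $\tau_w$ is an $\FF$-combination of the
$z\leq w$, in which $w$ has nonzero coefficient.

An equivariant class on $X$ will be recorded by its restrictions to the
$T$-fixed points, that is, as a function $F: W/W_P\to\FF$. Pair such functions
with $\FF[W]$ by $\langle \sum_z a_z z,\, F\rangle := \sum_z a_z F(zW_P)$.
Since $\tau_i-1 = \frac{1+\alpha_i}{\alpha_i}(r_i-1)$, the value
$\langle\tau_w,F\rangle$ depends only on the coset $wW_P$. For $w\in W^P$ it is
the integral of $F$ against the equivariant Chern-Schwartz-MacPherson class of
$X_w^\circ$; see \cite{AM}, or Lemma \ref{lem:BS} below.

\subsection{The Segre-MacPherson basis}

By the triangularity just noted, there are unique functions $\zeta^u$,
$u\in W^P$, such that
\begin{equation}\label{eq:dual}
  \langle \tau_w,\zeta^u\rangle = \delta_{wu}
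  \qquad\text{for all } w\in W^P .
\end{equation}
These are the \defn{Segre-MacPherson classes} of the cells $X^u_\circ$. When
$G$ is finite-dimensional, $\zeta^u=c^T_{SM}(X^u_\circ)/c^T(TX)$ by
\cite{AMSS}. In infinite dimensions one takes \eqref{eq:dual} as the
definition, as is done in affine type in \cite{FGSX}.

Let $Q=(i_1,\ldots,i_k)$ be a reduced word for $z$, and let
$\beta_j:=r_{i_1}\cdots r_{i_{j-1}}\alpha_{i_j}$. Substituting
\begin{equation}\label{eq:r}
  r_i=\frac{1}{1+\alpha_i}\,(1+\alpha_i\tau_i)
\end{equation}
into $z=r_{i_1}\cdots r_{i_k}$, starting from the right, gives Su's restriction
formula \cite{SuRestriction}
\begin{equation}\label{eq:restriction}
  \zeta^u(z) = \frac{1}{\prod_{j}(1+\beta_j)}\
  \sum_{R\subseteq Q,\ \prod R\,\in\, uW_P}\ \prod_{j\in R}\beta_j .
\end{equation}
Here $\prod R\in W$ is the product of the subword $R$, which need not be
reduced. The lowest-degree part of \eqref{eq:restriction} is the formula of
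\cite{AJS,Billey} for an equivariant Schubert class.

\subsection{Multiplying in this basis}

For $m\geq 1$ and $u_1,\ldots,u_m\in W^P$, define structure constants by
$$ \zeta^{u_1}\cdots\zeta^{u_m}
   = \sum_{w\in W^P} e^w_{u_1,\ldots,u_m}\,\zeta^w,
   \qquad\text{so that}\qquad
   e^w_{u_1,\ldots,u_m}=\langle\tau_w,\ \zeta^{u_1}\cdots\zeta^{u_m}\rangle . $$
The sum may be infinite, but at each fixed point only finitely many of its
terms are nonzero.

\begin{Theorem}\label{thm:sign}
  Let $u_1,\ldots,u_m,w\in W^P$ and $d:=\ell(w)-\sum_i\ell(u_i)$. Then
  $(-1)^d\, e^w_{u_1,\ldots,u_m}$ can be written as a polynomial with
  nonnegative integer coefficients in the fractions
  $$ \frac{-\beta}{1+\gamma}\,, \qquad
     \beta,\gamma \text{ positive roots (real or imaginary).} $$
\end{Theorem}

Expanding each $1/(1+\gamma)$ as a geometric series in $-\gamma$ gives the
following.

\begin{Corollary}\label{cor:series}
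  Write $e^w_{u_1,\ldots,u_m}$ as a power series in the simple roots. The
  coefficient of any monomial of degree $k$ is $(-1)^{d+k}$ times a
  nonnegative integer.
\end{Corollary}

The case $k=0$ says that the nonequivariant constants alternate in sign. When
$d\leq 0$, the terms of degree $k=-d$ make up the structure constant for
equivariant Schubert classes, so the corollary also contains the positivity
theorems of Kumar-Nori \cite{KumarNori} and Graham \cite{Graham}.

To compute examples we use a formula with cancellations. It is due to Su in
finite type \cite{SuStructure}, where it generalizes the formula of Goldin and
Knutson for Schubert classes \cite{GK}. We check it in our setting in
\S\ref{sec:operator}; the theorems do not depend on it.

\begin{Proposition}\label{prop:operator}
  If $Q$ is a reduced word for $w\in W^P$, then
  $$ e^w_{u,v} =
     \sum_{\substack{R,S\subseteq Q\\ \prod R\in uW_P,\ \prod S\in vW_P}}
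     \left(\prod_{q\in Q}\frac{1}{1+\alpha_q}\,A_q\right)\cdot 1,
     \qquad
     A_q:=\begin{cases}
       \alpha_q r_q & q\in R\cap S,\\
       -(1+\partial_q) & q\notin R\cup S,\\
       r_q & \text{otherwise.}
     \end{cases} $$
\end{Proposition}

{\em Example.} For $X=\PP^1$ we get
$$ -e^r_{1,1}\ =\ e^r_{1,r}\ =\ \frac1{1+\alpha}
   \ =\ 1+\frac{-\alpha}{1+\alpha},
   \qquad\qquad -e^r_{r,r}\ =\ \frac{-\alpha}{1+\alpha}. $$

{\em Example.} Take $P=B$ in rank two, with $r_1\alpha_2=\alpha_2+a\alpha_1$
and $r_2\alpha_1=\alpha_1+b\alpha_2$ for integers $a,b\geq1$. Writing
$\beta=r_1\alpha_2$, we have
$$ e_{1,1}^{r_1r_2}
   = \frac1{1+\alpha_1}\,(1+\partial_1)\cdot\frac1{1+\alpha_2}
   = \frac{1}{(1+\alpha_1)(1+\beta)}+\frac{a}{(1+\alpha_2)(1+\beta)} . $$
For $w=r_1r_2r_1$, each of $R$ and $S$ is either empty or the subword
$1\,{-}\,1$, and the constant term of $-e^{w}_{1,1}$ comes to
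$$ 1+a-b+ab+ab^2 . $$
This is $3$ for $SL_3$ and $13$ for affine $SL_2$. Because of the term $-b$,
the positivity in Theorem~\ref{thm:sign} does not hold coefficient by
coefficient in $a$ and $b$.

\subsection{What the constants count}\label{ssec:count}

Fix a dominant integral weight $\lambda$ with stabilizer $W_P$. Then $X$ maps
to the projectivization of the maximal integrable module of highest weight
$\lambda$. For $z\in W^P$, let the \defn{Pl\"ucker coordinate} $p_z$ be a
nonzero linear form on this module that kills all weight spaces other than the
one-dimensional space of weight $z\lambda$. Given $w$, the group $U$ acts on
the Schubert variety $X_w:=\overline{X_w^\circ}$, and on its linear span,
through a finite-dimensional unipotent quotient $V$.

\begin{Theorem}\label{thm:count}
  In the notation of Theorem \ref{thm:sign}, let $(g_1,\ldots,g_m)\in V^m$ be
  general. Then
  $$ \Sigma:=\{x\in X_w^\circ\ :\
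     g_ix\in X^{u_i}_\circ\text{ for } i=1,\ldots,m\} $$
  is empty or smooth of pure dimension $d$, and the function
  \begin{equation}\label{eq:f}
    f(x):=\prod_{i=1}^m\frac{p_w(x)}{p_{u_i}(g_ix)}
  \end{equation}
  has finitely many critical points on $\Sigma$. Counted with multiplicity,
  their number is
  $$ (-1)^d\,\chi(\Sigma)
     \ =\ (-1)^d\,e^w_{u_1,\ldots,u_m}\big|_{\alpha=0}\,. $$
\end{Theorem}

{\em Example.} Return to $e_{1,1}^{r_1r_2}$, with $\lambda$ the sum of the
fundamental weights. In coordinates $x,y$ on $X_w^\circ\cong\CC^2$, the surface
$\Sigma$ is the complement of $x(x-c)\,y\,(y-h(x))=0$, where $h$ is a general
polynomial of degree $a$, and $1/f$ is proportional to the left side of this
equation. At a critical point, $y=h(x)/2$ and the logarithmic derivative of
$x(x-c)h(x)^2$ vanishes. There are $1+a$ solutions, as predicted.

\medskip

For finite-dimensional $G$, the sign of the nonequivariant constants was
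conjectured by Mihalcea and by Knutson and Zinn-Justin; see
\cite[Conjecture D]{KumarConj}. The puzzles of \cite{KZJ} establish it for
type $A$ flag manifolds with at most three steps. Sch\"urmann, Simpson and Wang
\cite{SSW} proved it for all finite-dimensional $G/P$ and all $m\geq2$, using a
vanishing theorem for perverse sheaves on a complete homogeneous variety. Their
result is the closest to ours. It is not equivariant, and its hypotheses do not
cover Kac-Moody flag varieties. They also ask whether the signed Euler
characteristic of a general intersection of smooth affine subvarieties counts
anything, and Theorem \ref{thm:count} answers this for Schubert cells. Finding
an Euler characteristic from the zeros of a logarithmic $1$-form is the method
of \cite{CHKS,Huh}, and the limit of graphs of $s\dlog f$ that we use for
Theorem \ref{thm:sign} is modeled on Ginzburg's construction of characteristic
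cycles \cite{Ginzburg}. What we have to supply is a compactification on which
$f$ has a zero or a pole along {\em every} boundary divisor.

We do not obtain a cancellation-free combinatorial rule, nor Kumar's stronger
conjecture \cite[Conjecture B]{KumarConj} that the Chern-Schwartz-MacPherson
classes of Richardson cells are Schubert positive. The constants
$e^w_{u_1,\ldots,u_m}$ make sense for noncrystallographic Coxeter groups too,
but our proof needs the group $G$.

\section{Ingredients of the proof}\label{sec:ingredients}

\subsection{Charts on $X$}

We use the following standard facts, for which see
\cite[Chapter VII]{KumarBook}.

\begin{enumerate}
\item[(G1)] The Schubert variety $X_w=\coprod_{z\leq w}X_z^\circ$ is
  projective. The cells $X^u_\circ$ partition $X$, and
  $X^u:=\coprod_{y\geq u}X^y_\circ$ is closed. The $T$-fixed points of $X$ are
  the points $zP/P$, which we denote simply by $z$.
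\item[(G2)] The quotient $V$ of \S\ref{ssec:count} can be taken by a subgroup
  normal in $B$. Then $T$ acts on $V$ by conjugation, and the exponential map
  identifies $V$ with a $T$-representation whose weights are positive roots.
\item[(G3)] For $z\in W^P$, let $H_z$ be the $z$-conjugate of the unipotent
  ind-group opposite to $P$, and put $H_z^+:=H_z\cap U$ and
  $H_z^-:=H_z\cap U^-$. The map $h\mapsto hz$ is an isomorphism from $H_z$ onto
  a $T$-stable open set $O_z\subseteq X$. It carries $H_z^+$ onto the affine
  space $X_z^\circ$, and $H_z^-$ onto $X^z_\circ$. Multiplication
  $H_z^+\times H_z^-\to H_z$ is an isomorphism of ind-varieties.
\end{enumerate}

In particular the $O_z$ cover $X$. Since $U$ raises weights, $U^-$ lowers them,
and $y>z$ in $W^P$ implies $y\lambda<z\lambda$, we also have
\begin{equation}\label{eq:plucker}
  X_w^\circ=\{x\in X_w:\ p_w(x)\neq0\},\qquad
  X^u_\circ=\{x\in X^u:\ p_u(x)\neq0\}.
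\end{equation}

Let $R_{u,z}:=X^u_\circ\cap X_z^\circ$. The next lemma lets us study the
infinite-dimensional cell $X^u_\circ$ locally, inside the finite-dimensional
space $X_z^\circ$. The same device is used in finite type in \cite{KWY}.

\begin{Lemma}\label{lem:chart}
  Let $u,z\in W^P$.
  \begin{enumerate}
  \item There is a $T$-equivariant morphism $\pi_z:O_z\to X_z^\circ$, not
    depending on $u$, such that $\pi_z(z)=z$ and
    $\pi_z^{-1}(R_{u,z})=X^u_\circ\cap O_z$.
  \item For each $x\in O_z$, the map $H_z^+\to X_z^\circ$,
    $n\mapsto\pi_z(nx)$, is an isomorphism.
  \item $R_{u,z}$ is empty or smooth of pure dimension $\ell(z)-\ell(u)$, and
    $\chi(R_{u,z})=\delta_{uz}$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  Applying inversion to (G3), we see that multiplication
  $H_z^-\times H_z^+\to H_z$ is also an isomorphism. Set
  $\pi_z(h_-h_+z):=h_+z$ for $h_\pm\in H_z^\pm$. Then $x$ and $\pi_z(x)$ lie in
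  the same $U^-$-orbit, which gives (1).

  Identify both $H_z^+$ and $X_z^\circ$ with $H_z^-\backslash H_z$. For $x=hz$
  the map in (2) becomes right multiplication by $h$, whose inverse is right
  multiplication by $h^{-1}$.

  The cell $X_z^\circ$ is stable under $H_u^+$, so the isomorphism
  $H_u^+\times X^u_\circ\to O_u$ restricts to an isomorphism
  $H_u^+\times R_{u,z}\to X_z^\circ\cap O_u$. The target is open in
  $X_z^\circ$, and $\dim H_u^+=\ell(u)$. This gives the first half of (3). For
  the second, the Euler characteristic of a $T$-variety equals that of its
  fixed locus.
\end{proof}

\subsection{The family of all translates}

From now on fix $u_1,\ldots,u_m,w\in W^P$ and a reduced word
$Q=(i_1,\ldots,i_k)$ for $w$. Let
$$ Z:=P_{i_1}\times^B\cdots\times^BP_{i_k}/B $$
be its \defn{Bott-Samelson manifold}, and $\mu:Z\to X_w$ the multiplication
map. The loci where the $j$th coordinate lies in $B$ are the components of a
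simple normal crossings divisor $\partial Z$. Its complement is
$\mu^{-1}(X_w^\circ)$, which $\mu$ maps isomorphically to $X_w^\circ$.

A general choice of $(g_1,\ldots,g_m)$ would break the $T$-symmetry, so we
consider all choices together. Let $M:=V^m$, regarded through (G2) as a
$T$-representation, and let $N:=\dim M$. Then $S:=M\times Z$ is a smooth
$T$-variety. It is covered by the $T$-stable open sets
$$ S_{\mathbf z}:=\{(g,x)\ :\ g_i\,\mu(x)\in O_{z_i}\text{ for all } i\},
   \qquad \mathbf z=(z_1,\ldots,z_m),\quad z_i\leq w . $$

\begin{Lemma}\label{lem:smooth}
  The following $T$-equivariant morphism is smooth:
  $$ \Phi:\ S_{\mathbf z}\to Z\times X_{z_1}^\circ\times\cdots\times X_{z_m}^\circ,
     \qquad
     (g,x)\mapsto\big(x,\ \pi_{z_1}(g_1\mu(x)),\ldots,\pi_{z_m}(g_m\mu(x))\big). $$
\end{Lemma}

\begin{proof}
  The source and target are smooth, so it suffices that $d\Phi$ be surjective.
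  Replacing $g_i$ by $ng_i$, for $n\in H_{z_i}^+$, changes only the
  $X_{z_i}^\circ$ component of $\Phi$. By Lemma \ref{lem:chart}(2), the image of
  $d\Phi$ therefore contains the tangent space of each factor $X_{z_i}^\circ$.
  It also projects onto the tangent space of $Z$.
\end{proof}

Define $T$-stable locally closed subvarieties of $S$ by
$$ Y_i^\circ:=\{(g,x):\ g_i\,\mu(x)\in X^{u_i}_\circ\},\qquad\qquad
   Y^\circ:=\big(M\times(Z\setminus\partial Z)\big)\cap
   \bigcap_{i=1}^m Y_i^\circ . $$
The fiber of $Y^\circ$ over $g\in M$ is the set $\Sigma$ of
Theorem~\ref{thm:count}. By \eqref{eq:plucker}, $Y^\circ$ is cut out of the
affine space $M\times X_w^\circ$ by closed conditions and by the nonvanishing
of the regular functions $p_{u_i}(g_ix)/p_w(x)$. So $Y^\circ$ is affine, and
\eqref{eq:f} defines an invertible function $f$ on it. The torus scales $f$ by
a character, so the $1$-form $\dlog f$ is $T$-invariant.

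\subsection{The compactification}

We need resolution of singularities in its functorial form
\cite[Theorems 3.35 and 3.36]{Kollar}. To a reduced variety $A$ with a smooth
dense open subset $A^\circ$, it assigns a projective morphism $\wt A\to A$ that
is an isomorphism over $A^\circ$, with $\wt A$ smooth and
$\partial\wt A:=\wt A\setminus A^\circ$ a simple normal crossings divisor.
(First resolve $A$, then principalize the ideal of $A\setminus A^\circ$.) The
construction commutes with pullback along smooth morphisms, and consequently
algebraic group actions lift to it.

\begin{Proposition}\label{prop:model}
  Suppose $Y^\circ\neq\emptyset$. There are a smooth $T$-variety $\wt Y$ of pure
  dimension $N+d$, a $T$-stable simple normal crossings divisor
  $D\subset\wt Y$, and a projective $T$-morphism $\rho:\wt Y\to S$ identifying
  $\wt Y\setminus D$ with $Y^\circ$, such that $f$ has nonzero order along
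  every component of $D$.
\end{Proposition}

\begin{proof}
  Let $Y_i$ be the closure of $Y_i^\circ$ in $S$. Fix $\mathbf z$, and let $R_i$
  be the closure of $R_{u_i,z_i}$ in $X_{z_i}^\circ$. By Lemmas \ref{lem:chart}
  and \ref{lem:smooth}, the pair $(Y_i,Y_i^\circ)$ is, on $S_{\mathbf z}$, the
  pullback of $(R_i,R_{u_i,z_i})$ along a smooth morphism. In particular
  $Y_i^\circ$ is smooth of pure codimension $\ell(u_i)$. Resolve each of these
  pairs {\em separately}, and put
  $$ \wt Y:=\wt Y_1\times_S\cdots\times_S\wt Y_m . $$
  Let $D_0\subset\wt Y$ be the preimage of $\partial Z$, let $D_i$ be the
  preimage of $\partial\wt Y_i$, and let $D:=D_0\cup\cdots\cup D_m$. Then
  $\wt Y\setminus D=Y^\circ$. By functoriality there is a Cartesian square
  \begin{equation}\label{eq:square}
    \begin{array}{ccc}
      \rho^{-1}(S_{\mathbf z}) & \longrightarrow &
        Z\times\wt R_1\times\cdots\times\wt R_m\\[4pt]
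      \big\downarrow && \big\downarrow\\[4pt]
      S_{\mathbf z} & \overset{\Phi}{\longrightarrow} &
        Z\times X_{z_1}^\circ\times\cdots\times X_{z_m}^\circ .
    \end{array}
  \end{equation}
  Its top arrow is smooth, and $D_0,D_1,\ldots,D_m$ are the preimages of the
  boundaries of the $m+1$ factors at upper right. Hence $\wt Y$ is smooth of
  dimension $\dim S-\sum_i\ell(u_i)=N+d$, the divisor $D$ has simple normal
  crossings, and no two of the $D_i$ share a component.

  Now $p_w(\mu(x))$ and the $p_{u_i}(g_i\mu(x))$ are sections of one line bundle
  on $\wt Y$. By \eqref{eq:plucker}, their zero sets are exactly $D_0$ and the
  $D_i$ respectively. So $f$ vanishes along each component of $D_0$, and has a
  pole along each component of each $D_i$ with $i\geq1$.
\end{proof}

\begin{Lemma}\label{lem:residue}
  Let $\eta$ be a regular $1$-form on $\wt Y$, and $s\in\CC^\times$. As a
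  section of $\Omega^1_{\wt Y}(\log D)$, the form $\eta-s\dlog f$ has no zeros
  on $D$.
\end{Lemma}

\begin{proof}
  Near a point of $D$, choose coordinates $t_j$ vanishing there, with
  $D=\{t_1\cdots t_l=0\}$. Then $f$ is a unit times $t_1^{a_1}\cdots t_l^{a_l}$,
  with $a_1\neq0$. At that point the coefficient of $dt_1/t_1$ in
  $\eta-s\dlog f$ is $-sa_1$.
\end{proof}

\section{The structure constants as pushforwards}\label{sec:push}

For a smooth $T$-variety $A$ with a $T$-stable simple normal crossings boundary
$\partial A$, we abbreviate the total equivariant Chern class
$c^T(T_A(-\log\partial A))$ to $c_{\log}(A)$. This is the equivariant
Chern-Schwartz-MacPherson class of the indicator function of
$A\setminus\partial A$, as one sees by inclusion-exclusion over the closed
boundary strata. Such classes commute with proper pushforward, where a
constructible function is pushed forward by taking Euler characteristics of
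fibers \cite{Ohmoto}.

The $T$-fixed points of $Z$ are indexed by the subwords $J\subseteq Q$, and
$\mu(J)=(\prod J)P/P$. Write $\epsilon(J)$ for the product of the tangent
weights of $Z$ at $J$.

\begin{Lemma}\label{lem:BS}
  For any $F:W/W_P\to\FF$, we have
  $\displaystyle\ \langle\tau_w,F\rangle
   =\sum_{J\subseteq Q}\frac{c_{\log}(Z)|_J}{\epsilon(J)}\,F(\mu(J)).$
\end{Lemma}

\begin{proof}
  Let $y_j$ be the product of the letters of $J$ in positions $\leq j$. The
  tangent weights at $J$ are $\gamma_j:=-y_j\alpha_{i_j}$ for $1\leq j\leq k$.
  The $j$th component of $\partial Z$ contains the point $J$ exactly when
  $j\notin J$, and then its normal weight is $\gamma_j$. Therefore
  $$ \frac{c_{\log}(Z)|_J}{\epsilon(J)}
     =\prod_{j\notin J}\frac1{\gamma_j}\ \prod_{j\in J}\frac{1+\gamma_j}{\gamma_j}
     =\prod_{j\notin J}y_{j-1}\!\left(\frac{-1}{\alpha_{i_j}}\right)
      \prod_{j\in J}y_{j-1}\!\left(\frac{1+\alpha_{i_j}}{\alpha_{i_j}}\right). $$
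  This is the coefficient contributed by $J$ when one multiplies out
  $\tau_{i_1}\cdots\tau_{i_k}$.
\end{proof}

Let $\varphi:\wt Y\to M$ be the composite of $\rho$ with the projection. It is
projective, and $\varphi_*$ takes values in $H_T^*(M)=H_T^*$. Let
$\theta_1,\ldots,\theta_N$ be the weights of $M$, all of them positive roots.

\begin{Proposition}\label{prop:push}
  If $Y^\circ=\emptyset$ then $e^w_{u_1,\ldots,u_m}=0$. Otherwise
  $$ e^w_{u_1,\ldots,u_m}
     =\frac{\varphi_*\,c_{\log}(\wt Y)}{\prod_{j=1}^N(1+\theta_j)} . $$
\end{Proposition}

\begin{proof}
  The construction of $\wt Y$ makes sense when $Y^\circ$ is empty, and then
  gives the empty variety, so we treat both cases together. For $u,z\in W^P$,
  let $\nu:\wt R\to X_z^\circ$ be the functorial resolution of the closure of
  $R_{u,z}$, and define
  $$ \sigma^u(z):=\frac{\big(\nu_*\,c_{\log}(\wt R)\big)\big|_z}
                       {c^T(T_zX_z^\circ)} . $$
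  We first prove the formula with $\sigma^u$ in place of $\zeta^u$.

  The fixed points of $S$ are the $(1,J)$. Given $J$, put $z=\mu(J)$, and use
  the square \eqref{eq:square} for $\mathbf z=(z,\ldots,z)$. Over
  $S_{\mathbf z}$, the logarithmic tangent bundle of $\wt Y$ maps onto the
  pullback of that of $Z\times\wt R_1\times\cdots\times\wt R_m$, with kernel the
  pullback of the relative tangent bundle $T_\Phi$. At $(1,J)$ we have
  $c^T(T_\Phi)=\prod_j(1+\theta_j)\big/c^T(T_zX_z^\circ)^m$. Smooth base change
  and the projection formula now give
  $$ \big(\rho_*\,c_{\log}(\wt Y)\big)\big|_{(1,J)}
     =\prod_j(1+\theta_j)\cdot c_{\log}(Z)|_J\cdot\prod_i\sigma^{u_i}(z). $$
  Integrate over $\{1\}\times Z$ by localization, and apply Lemma \ref{lem:BS}:
  \begin{equation}\label{eq:sigma}
    \varphi_*\,c_{\log}(\wt Y)
    =\prod_j(1+\theta_j)\cdot
     \langle\tau_w,\ \sigma^{u_1}\cdots\sigma^{u_m}\rangle .
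  \end{equation}

  It remains to see that $\sigma^u=\zeta^u$. Take $m=1$ and $u_1=u$. Since $V$
  preserves $X_w^\circ$, every fiber of $Y^\circ\to M$ is then isomorphic to
  $R_{u,w}$. By Lemma \ref{lem:chart}(3), the indicator function of $Y^\circ$
  pushes forward to the constant function $\delta_{uw}$ on $M$. So the left side
  of \eqref{eq:sigma} is $\delta_{uw}\prod_j(1+\theta_j)$. Thus
  $\langle\tau_w,\sigma^u\rangle=\delta_{uw}$ for all $w\in W^P$, which is the
  defining property \eqref{eq:dual} of $\zeta^u$.
\end{proof}

\section{The operator formula}\label{sec:operator}

\begin{proof}[Proof of Proposition \ref{prop:operator}]
  Form $\FF[W]\otimes_\FF\FF[W]$ from two copies of the left vector space
  $\FF[W]$, and let $\FF[W]$ act on it by
  $z\cdot(h\,y\otimes y')=z(h)\,zy\otimes zy'$. Then $e^w_{u,v}$ is the pairing
  of $\tau_w\cdot(1\otimes1)$ with $\zeta^u\otimes\zeta^v$. By \eqref{eq:r},
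  for $h\in\FF$ we have
  \begin{align*}
    (1+\alpha_i)\,\tau_i\cdot(h\,\tau_y\otimes\tau_{y'})
    ={}& -(h+\partial_ih)\ \tau_y\otimes\tau_{y'}
       \ +\ r_i(h)\,\big(\tau_{r_iy}\otimes\tau_{y'}
                          +\tau_y\otimes\tau_{r_iy'}\big)\\
       &+\ \alpha_i\,r_i(h)\ \tau_{r_iy}\otimes\tau_{r_iy'} .
  \end{align*}
  Apply this once for each letter of $Q$, and use that
  $\langle\tau_y,\zeta^u\rangle$ is $1$ for $y\in uW_P$ and $0$ otherwise.
\end{proof}

\section{Proofs of Theorems \ref{thm:sign} and \ref{thm:count}}

Write $e:=e^w_{u_1,\ldots,u_m}$. By Proposition \ref{prop:push}, both theorems
are trivial when $Y^\circ$ is empty, so assume that it is not. We start with
the count, which uses a single fiber of $\varphi$.

\begin{proof}[Proof of Theorem \ref{thm:count}]
  By generic smoothness, there is a dense open subset of $M$ over which $\wt Y$
  and all the intersections of components of $D$ are smooth. For $g$ in that
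  subset, the fiber $\wt Y_g$ is empty or smooth projective of pure dimension
  $d$, and $D_g:=D\cap\wt Y_g$ is a simple normal crossings divisor with
  complement $\Sigma$. By Proposition \ref{prop:push}, the constant term of $e$
  is the degree-zero part of $\varphi_*c_{\log}(\wt Y)$, and this can be computed
  nonequivariantly on the fiber. The normal bundle of the fiber is trivial, so
  $$ e\big|_{\alpha=0}
     =\int_{\wt Y_g}c_d\big(T_{\wt Y_g}(-\log D_g)\big)=\chi(\Sigma). $$

  The restriction of $f$ has nonzero order along each component of $D_g$. As in
  Lemma \ref{lem:residue}, the section $\dlog f$ of
  $\Omega^1_{\wt Y_g}(\log D_g)$ has no zeros on $D_g$. Its zero scheme is
  therefore the critical scheme of $f|_\Sigma$, and is closed both in the
  projective variety $\wt Y_g$ and in the affine variety $\Sigma$. Hence it is
  finite, and its length is
  $\int c_d\big(\Omega^1_{\wt Y_g}(\log D_g)\big)=(-1)^d\chi(\Sigma)$.
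\end{proof}

For the equivariant statement we let $g$ vary, and record at each critical
point the derivative of $\log f$ with respect to $g$. Let $\CC^\times$ act on
$M^*\times\CC$ by scaling, with weight $\hbar$, and trivially on $\wt Y$. Let
$T$ act trivially on the factor $\CC$. We regard $\xi\in M^*$ as a constant
$1$-form on $M$. On $\wt Y\times M^*\times\CC$ consider the vector bundle
$\mathcal E:=\Omega^1_{\wt Y}(\log D)\otimes\CC_\hbar$, of rank $N+d$, and its
$(T\times\CC^\times)$-equivariant section
$$ (y,\xi,s)\ \longmapsto\ (\varphi^*\xi-s\dlog f)(y). $$
Let $C$ be the zero scheme of this section, and let $\psi$ be the proper map
$$ \psi:=\varphi\times\mathrm{id}:\ \wt Y\times M^*\times\CC
   \ \longrightarrow\ M\times M^*\times\CC=T^*M\times\CC . $$

\begin{Lemma}\label{lem:isotropic}
  Every fiber of $\psi(C)\to\CC$ has dimension at most $N$. Over $s\neq0$, the
  map $C\to\psi(C)$ is finite.
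\end{Lemma}

\begin{proof}
  Let $C_s$ be the fiber of $C$ over $s$, and let $\vartheta$ be the tautological
  $1$-form on $T^*M$, so that $d\vartheta$ is symplectic. Partition $C_s$ into
  finitely many smooth locally closed subvarieties $A$, each lying over a single
  open stratum of the pair $(\wt Y,D)$. We claim that $\psi^*\vartheta$ is closed
  on each $A$.

  If $s\neq0$, then $A$ lies over $Y^\circ$ by Lemma \ref{lem:residue}, and the
  equations of $C$ give $\psi^*\vartheta=s\dlog f$ on $A$. Suppose $s=0$. Near a
  point of the stratum, choose coordinates with $D=\{t_1\cdots t_l=0\}$, so that
  the stratum is $\{t_1=\cdots=t_l=0\}$. Write $\varphi^*\xi=\sum_jb_j\,dt_j$.
  The forms $dt_j$ with $j>l$ are part of a basis of
  $\Omega^1_{\wt Y}(\log D)$, so their coefficients $b_j$ vanish on $A$. The
  remaining $dt_j$ restrict to zero on $A$. Thus $\psi^*\vartheta=0$ on $A$, and
  the claim holds in both cases.

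  By generic smoothness, $d\vartheta$ now vanishes on a dense open subset of each
  component of $\overline{\psi(A)}$. An isotropic subvariety of $T^*M$ has
  dimension at most $N$, which proves the first statement.

  Over $s\neq0$, the scheme $C$ is closed in the affine variety
  $Y^\circ\times M^*\times\CC^\times$, again by Lemma~\ref{lem:residue}. Its map
  to $T^*M\times\CC^\times$ is then both affine and proper, hence finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
  We work in $(T\times\CC^\times)$-equivariant Chow groups \cite{EG}. The top
  Chern class of $\mathcal E$ localizes to a class of dimension $N+1$ on $C$.
  Wherever $C$ has this expected dimension, the localized class is the
  fundamental cycle of $C$ \cite[Proposition 14.1]{Fulton}.

  Push this class forward to $\psi(C)$. By Lemma \ref{lem:isotropic},
  $\dim\psi(C)\leq N+1$, so the result is an integer combination $\Lambda$ of
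  the $(N+1)$-dimensional components of $\psi(C)$. By the same lemma none of
  these components lies in $\{s=0\}$, so the coefficients can be read off over
  $s\neq0$. There $C$ is finite over its image, hence of the expected dimension,
  and $\Lambda$ is the pushforward of its fundamental cycle. Therefore
  $\Lambda$ is effective. So is its intersection $\Lambda_0$ with the divisor
  $s=0$, an invariant cycle of codimension $N$ in $T^*M$. In $H_T^*[\hbar]$ we
  have
  \begin{equation}\label{eq:Lambda}
    [\Lambda_0]=[\Lambda]=\psi_*\,c_{N+d}(\mathcal E)
    =\sum_{j}\hbar^{N+d-j}\ \varphi_*\,c_j^T\big(\Omega^1_{\wt Y}(\log D)\big).
  \end{equation}

  The weights of $T^*M$ are the $\theta_j$ and the $\hbar-\theta_j$. A Gr\"obner
  degeneration replaces an invariant subvariety of a torus representation by an
  effective sum of coordinate subspaces with the same equivariant class, and
  the class of a coordinate subspace is the product of its normal weights
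  \cite[\S8.5]{MS}. Hence there are integers $n_{I,I'}\geq0$, indexed by the pairs
  of subsets $I,I'\subseteq\{1,\ldots,N\}$ with $|I|=|I'|$, such that
  $$ [\Lambda_0]=\sum_{I,I'}n_{I,I'}
     \prod_{j\in I}\theta_j\prod_{j\notin I'}(\hbar-\theta_j). $$
  Set $\hbar=-1$. The right side of \eqref{eq:Lambda} becomes
  $(-1)^{N+d}\varphi_*c_{\log}(\wt Y)$, so
  $$ (-1)^d\,\varphi_*\,c_{\log}(\wt Y)
     =\sum_{I,I'}n_{I,I'}\prod_{j\in I}(-\theta_j)
      \prod_{j\notin I'}(1+\theta_j). $$
  Dividing by $\prod_j(1+\theta_j)$ and using Proposition \ref{prop:push}, we
  obtain
  $$ (-1)^d\,e=\sum_{|I|=|I'|}n_{I,I'}\,
     \frac{\prod_{j\in I}(-\theta_j)}{\prod_{j\in I'}(1+\theta_j)} . $$
  The $\theta_j$ are positive roots, so this has the required form.
\end{proof}

\end{document}
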